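\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}

\title{An Energy Identity for the Curvature\\ of Hitchin Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
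\maketitle

\begin{abstract}
Let $\M$ be the moduli space of stable trace-free Higgs bundles of rank $r$ with fixed determinant of coprime degree on a curve of genus $g$, where $r,g\geq2$ and $(r,g)\neq(2,2)$. We prove that the mean of $|\Rm|^2$ over a geodesic ball of radius $R$ in the Hitchin metric is
$$
\frac{4r(r-1)(2r+1)(r^2-1)(g-1)^2}{\pi R^2}+O(R^{-3}).
$$
We also locate this curvature. After rescaling, $|\Rm|^2\dd V$ converges to a measure on the discriminant, with the density predicted by the Ooguri--Vafa model. No model for the metric near a singular fiber is used. The total is computed by an equivariant Chern--Weil identity, and its distribution by a closed positive current on the Hitchin base.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

A moduli space of Higgs bundles carries a complete hyperk\"ahler metric and a proper holomorphic Lagrangian fibration over a vector space \cite{Hit1,Hit2,Nit,Sim}. Gaiotto, Moore and Neitzke proposed a description of the metric at infinity \cite{GMN1,GMN2}. Away from the singular fibers it should approach the semiflat metric. Transversally to a generic singular fiber it should resemble the Ooguri--Vafa metric \cite{OV}, which has one Taub--NUT bubble at the node.

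The statement on the regular locus is now a theorem \cite{MSWW,DN,Fre,Moc}. Work that reaches the discriminant treats special strata \cite{HHL} or the metric on the base \cite{HWX}. In rank two, Cao determined the volume growth of geodesic balls \cite{Cao}. The singular fibers can be discarded in that problem, because they carry no volume.

For the curvature, the situation is reversed: the regular locus contributes only to lower order. The Taub--NUT metric has $\int|\Rm|^2=8\pi^2$. The Ooguri--Vafa picture therefore predicts that the curvature energy of a large ball is asymptotically $8\pi^2$ times the volume of the critical locus inside it, and that worse singular fibers add nothing. For elliptic K3 surfaces, the metric near the singular fibers is known from gluing constructions \cite{GW,CVZ}. On compact hyperk\"ahler manifolds, the total energy is a characteristic number \cite{HS}, which Sawon related to the degree of the discriminant \cite{Saw}. For the Hitchin moduli spaces of closed curves, we know of no earlier determination even of the order of growth. We prove the predicted identity in every rank.

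Throughout, $X$ is a compact Riemann surface of genus $g\geq2$, the rank is $r\geq2$, and
$$
(r,g)\neq(2,2),\qquad k:=(r^2-1)(g-1).
$$

\begin{definition}
Fix a line bundle $\Lambda$ of degree coprime to $r$. Let $\M$ be the moduli space of stable Higgs bundles $(E,\Phi)$ of rank $r$ with $\det E\simeq\Lambda$ and $\tr\Phi=0$. It is a complex manifold of dimension $2k$. The characteristic polynomial of $\Phi$ defines the proper map
$$
h:\M\longrightarrow\B:=\bigoplus_{j=2}^rH^0(X,K_X^j)\simeq\C^k .
$$
It is equivariant for the action $\delta_t(E,\Phi)=(E,t\Phi)$ of $\C^*$ on $\M$ and the action with weight $j$ on $H^0(K_X^j)$. The discriminant $\Delta\subset\B$ is the set of $b$ whose spectral curve $\Sigma_b$ is singular.
\end{definition}

\begin{definition}
Give $E$ its harmonic metric, and represent a tangent vector by a harmonic $\End_0E$-valued one-form $\tau$. As in \cite{Cao}, the Hitchin metric $g_{L^2}$ is normalized by
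$$
\|\tau\|^2=2\ii\int_X\tr\bigl(\tau^{1,0}\wedge(\tau^{1,0})^\dagger-\tau^{0,1}\wedge(\tau^{0,1})^\dagger\bigr).
$$
Its K\"ahler form is $\omega=\omega_I$, its holomorphic symplectic form is $\Omega=\omega_J+\ii\omega_K$, and $B(p,R)$ denotes a geodesic ball. We put $|\Rm|^2=\frac14R_{abij}R^{abij}$.
\end{definition}

\begin{definition}
Let $\lambda_1,\dots,\lambda_r$ be the roots of the polynomial $b\in\B$, viewed as multivalued one-forms on $X$. Set
$$
H(E,\Phi):=\ii\int_X\tr(\Phi\wedge\Phi^\dagger),\qquad
Q(b):=\ii\int_X\sum_j\lambda_j\wedge\overline{\lambda_j},\qquad
\omega_{\B}:=\ii\partial\bar\partial Q .
$$
For $t\geq1$ let $h_t:=h\circ\delta_{1/t}$, and define
$$
A(s):=\Vol\{H\leq s\},\qquad
\mathcal E(s):=\int_{\{H\leq s\}}|\Rm|^2\dd V,\qquad
\mu_t:=t^{2-2k}(h_t)_*\bigl(|\Rm|^2\dd V\bigr).
$$
The constants in the main results are
$$
D:=2r(r-1)(2r+1)(g-1),\qquad
\Pi:=\prod_{j=2}^rj^{(2j-1)(g-1)},\qquad
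C_{\Rm}:=\frac{8\pi^2D\,r^g(4\pi^3)^{k-1}}{\Pi\,(k-1)!}.
$$
\end{definition}

\begin{theorem}\label{thm:growth}
For every $p\in\M$, as $s,R\to\infty$,
\begin{align}
\mathcal E(s)&=C_{\Rm}(2s)^{k-1}+O(s^{k-3/2}),\label{eq:sublevel}\\
\int_{B(p,R)}|\Rm|^2\dd V&=C_{\Rm}R^{2k-2}+O(R^{2k-3}),\label{eq:ball}\\
\frac1{\Vol B(p,R)}\int_{B(p,R)}|\Rm|^2\dd V&=\frac{2kD}{\pi R^2}+O(R^{-3}).\label{eq:mean}
\end{align}
\end{theorem}

\begin{theorem}\label{thm:identity}
As $t\to\infty$, the measures $\mu_t$ converge weakly on $\B$ to
$$
\mu_\infty=8\pi^2\cdot r^g(4\pi^2)^{k-1}\cdot[\Delta]\wedge\frac{\omega_{\B}^{k-1}}{(k-1)!}.
$$
\end{theorem}

The last product is the Bedford--Taylor product with the integration current of $\Delta$. The middle factor is the volume of the singular locus of a generic singular fiber, by Lemma~\ref{lem:prym}. Thus each node contributes the energy of exactly one Taub--NUT space. This is an integrated statement: we do not prove pointwise convergence to the Ooguri--Vafa metric. The pair $(r,g)=(2,2)$ is excluded because its discriminant is reducible.

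We first show that $H-Q\circ h$ is bounded, so that balls agree with sublevel sets of $H$ up to a bounded change of radius. An equivariant Chern--Weil identity then expresses $\mathcal E(s)$ as an intersection number plus a term involving the derivative of the rotating Killing field. Homogeneity of the volume form controls that term, and a pencil of spectral curves evaluates the intersection number. For Theorem~\ref{thm:identity}, we turn the curvature into a closed positive $(1,1)$-current on $\B$. Its rescaled limits are supported on $\Delta$, so they are multiples of $[\Delta]$, and Theorem~\ref{thm:growth} fixes the multiple. The final section compares the constant with equivariant localization in rank two.

\subsection{Two normalizations}

Let $R_{ab}$ be the curvature two-forms in an orthonormal frame. Each lies in $\mathfrak{sp}(k)\subset\Lambda^2$, so it is primitive of type $(1,1)$. Since the first Chern form vanishes,
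\begin{equation}\label{eq:c2}
c_2=\frac{\tr(R\wedge R)}{16\pi^2}=-\frac1{8\pi^2}\sum_{a<b}R_{ab}\wedge R_{ab},
\qquad
c_2\wedge\frac{\omega^{2k-2}}{(2k-2)!}=\frac{|\Rm|^2}{8\pi^2}\dd V .
\end{equation}

On configuration space, $\omega$ is the sum of the Atiyah--Bott form $-\int_X\tr(a\wedge b)$ and a Higgs field term with a gauge-invariant primitive. If $\mathbb E$ is a universal bundle, the calculation of \cite[Section 9]{AB} therefore gives
\begin{equation}\label{eq:class}
[\omega]=\frac{2\pi^2}{r}\,c_2(\End\mathbb E)/[X].
\end{equation}
See \cite[Lemma 5.3]{Cao} for rank two with the present conventions.

\subsection{The spectral potential}

The function $\log\sum_j|\lambda_j|^2$ is plurisubharmonic in the coefficients of a polynomial, and integration preserves log-plurisubharmonicity. Hence $Q$ and $\log Q$ are plurisubharmonic. Moreover, $Q$ is continuous, positive away from $0$, and satisfies $Q(t\cdot b)=|t|^2Q(b)$. In particular it is proper. On $\B\setminus\Delta$, the form $\omega_{\B}$ is the special K\"ahler form.

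\section{Radial geometry and uniform estimates}

\subsection{The circle action and homogeneity}

Let $V$ generate the circle action with period $2\pi$, and let $\xi$ generate $\delta_t$ with respect to $\log t$. Then $\dd H=-\iota_V\omega$ and $\xi=\nabla H$. The vector $V$ is an orthogonal projection of $(0,\ii\Phi)$, so
\begin{equation}\label{eq:lip}
|V|^2=|\nabla H|^2\leq2H .
\end{equation}
Thus $\sqrt{2H}$ is $1$-Lipschitz. Scaling multiplies $\Omega$ by $t$, and hence multiplies $\dd V$ by $t^{2k}$. Writing $\Box=\operatorname{div}\nabla$, we obtain
\begin{equation}\label{eq:hom}
\delta_t^*\dd V=t^{2k}\dd V,\qquad \Box H=2k .
\end{equation}
We take \eqref{eq:lip} and the homogeneity of $\dd V$ from \cite[Section 2]{Cao}; their proofs do not depend on the rank.

The Hessian $S=\nabla\xi$ is symmetric and commutes with $I$. The identity $\mathcal L_\xi\omega_J=\omega_J$ says that
\begin{equation}\label{eq:hess}
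S+J^{-1}SJ=\mathrm{id}.
\end{equation}

\subsection{Comparison of the two energies}

\begin{lemma}\label{lem:schur}
There is a constant $C_0=C_0(r,g)$ such that $0\leq H-Q\circ h\leq C_0$ on $\M$.
\end{lemma}

\begin{proof}
By continuity we may assume that the spectral curve is smooth. Choose a connected branched cover $\pi:Y\to X$ on which the eigenvalues $\lambda_i$ are single-valued, and pull back $E$, $\Phi$ and the harmonic metric. Let $m$ be the slope of $\pi^*E$. For a $\Phi$-invariant subbundle $F$, let $\beta_F$ be the component of $\Phi$ from $F^\perp$ to $F$. The Hitchin equation and the Chern--Weil formula for subbundles give
\begin{equation}\label{eq:sub}
\ii\int_Y\tr(\beta_F\wedge\beta_F^\dagger)\leq2\pi\,(m\operatorname{rk}F-\deg F).
\end{equation}
In particular, $\deg F\leq m\operatorname{rk}F$.

Let $F_j$ be the subbundle generically spanned by the first $j$ eigenlines. The map
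$$
\prod_{i>j}(\Phi-\lambda_i):\pi^*E\longrightarrow F_j\otimes\pi^*K_X^{r-j}
$$
has generic rank $j$ and invariant kernel. Its image therefore has degree at least $jm$. It follows that
$$
jm-\deg F_j\leq j(r-j)(2g-2)\deg\pi .
$$

In a unitary frame adapted to the flag, $\Phi$ is triangular with diagonal entries $\lambda_i$. This proves the lower bound. Every entry above the diagonal occurs in some $\beta_{F_j}$. Summing \eqref{eq:sub} over $j$ and dividing by $\deg\pi$ proves the upper bound.
\end{proof}

\begin{corollary}\label{cor:dist}
For each $p\in\M$, the function $d(p,\cdot)-\sqrt{2H}$ is bounded. For each compact $K\subset\B$ there is a constant $C$ with $|\dd h_t|\leq C/t$ on $h_t^{-1}(K)$ for all $t\geq1$.
\end{corollary}

\begin{proof}
The lower bound for the distance follows from \eqref{eq:lip}. For the upper bound we may assume that $Q(h(x))=\tau^2\geq1$, since the remaining points form a relatively compact set. The point $y=\delta_{1/\tau}x$ lies in the compact set $\{Q\circ h=1\}$. By \eqref{eq:lip} and Lemma~\ref{lem:schur}, the path $\delta_ty$ from $y$ to $x$ has length at most
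$$
\int_1^\tau\sqrt{2t^2+2C_0}\,\frac{\dd t}{t}\leq\sqrt2\,\tau+C\leq\sqrt{2H(x)}+C .
$$

Consequently $h_t^{-1}(K)\subset B(p,at)$ for some $a$ independent of $t$. On $B(p,2at)$ the components of $h_t$ are harmonic and uniformly bounded, because $Q\circ h_t\leq H/t^2$. The metric is complete and Ricci-flat, so the Cheng--Yau gradient estimate \cite{CY} gives the second assertion.
\end{proof}

\subsection{Curvature over the regular locus}

The next proposition is the only place where metric asymptotics enter. It is needed for Theorem~\ref{thm:identity} but not for Theorem~\ref{thm:growth}.

\begin{proposition}\label{prop:regular}
For compact $K\subset\B\setminus\Delta$ there is a constant $C$ such that $|\Rm|\leq Ct^{-2}$ on $h_t^{-1}(K)$ for all $t\geq1$.
\end{proposition}

\begin{proof}
Write $\asymp$ for equivalence of metrics with constants independent of $t$, and let $g_{\B}$ be a Euclidean metric. We claim that over compact subsets of $\B\setminus\Delta$,
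\begin{equation}\label{eq:equiv}
\delta_t^*g_{L^2}\asymp g_{L^2}+t^2h^*g_{\B}.
\end{equation}

Consider first Higgs bundles of degree zero. Mochizuki \cite[Theorem 4.7]{Moc} proves that, for a compact set $\mathcal K$ of Higgs bundles with smooth spectral curve, $g_{L^2}-g_{\mathrm{sf}}=O(e^{-ct})$ on $\delta_t\mathcal K$, measured by the semiflat metric $g_{\mathrm{sf}}$. The horizontal part of $g_{\mathrm{sf}}$ is pulled back from the base and is multiplied by $t^2$ under $\delta_t$. The vertical part is unchanged. This gives \eqref{eq:equiv} in degree zero.

For our degree we use Mochizuki's covering and twisting argument, as in \cite[Proposition 2.6]{Cao}. Pull back to a connected unramified cover of degree $r$, and twist by a line bundle of degree $-\deg\Lambda$. The result has degree zero and a smooth spectral curve. This operation commutes with $\delta_t$, multiplies the metric by $r$, and covers a linear injection of Hitchin bases. Hence \eqref{eq:equiv} pulls back.

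We now unwrap the fibers as in \cite{GTZ}. Over a small ball $U\Subset\B\setminus\Delta$, a holomorphic section and the Hamiltonian flows of $h$ define a holomorphic covering $\varpi:U\times\C^k\to h^{-1}(U)$. Let $\theta\in\mathbb R^{2k}$ be the coordinates of $y\in\C^k$ in a basis of the period lattice. After shrinking $U$, periodicity gives $\varpi^*g_{L^2}\asymp|\dd b|^2+|\dd\theta|^2$. For $\varpi_t(b,y)=\delta_t\varpi(b,ty)$, equation \eqref{eq:equiv} yields
$$
t^{-2}\varpi_t^*g_{L^2}\asymp|\dd b|^2+|\dd\theta|^2 .
$$
These are Ricci-flat K\"ahler metrics on a fixed complex manifold, uniformly equivalent to a fixed metric. Their curvatures are therefore uniformly bounded on compact subsets \cite{SW}. Since $\varpi_t$ maps $\{b\}\times\{\theta\in[0,1]^{2k}\}$ onto $h_t^{-1}(b)$, the proposition follows.
\end{proof}

\section{Hamiltonian integrals and the discriminant coefficient}

\subsection{Symplectic reduction and a Chern--Weil identity}

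\begin{definition}
Fix $s_0>\max_{h^{-1}(0)}H$, and set
$$
Z:=(\M\setminus h^{-1}(0))/\C^*,\qquad \PP:=[(\B\setminus0)/\C^*],\qquad \bar h:Z\to\PP .
$$
Integrals over these spaces are orbifold integrals. Put $e=c_1(\mathcal O_\PP(1))$, and use the same letter for its pullback to $Z$. Then $e^k=0$ and $\int_\PP e^{k-1}=1/\Pi$. The bundle $T\M$ descends to an orbifold bundle $\mathcal T$ on $Z$, and we set $\kappa:=-\ch_2(\mathcal T)$.
\end{definition}

Along an orbit of positive scalings outside $h^{-1}(0)$, the function $H$ increases strictly from a limit below $s_0$ to infinity. Thus $Z=H^{-1}(s)/S^1$ for every $s\geq s_0$. Let $\omega_s$ be the reduced form and $\sigma=[\omega_{s_0}]$. The pullback of $\sigma$ to $\M\setminus h^{-1}(0)$ is $[\omega]$. The Duistermaat--Heckman theorem \cite{DH} gives
\begin{equation}\label{eq:DH}
[\omega_s]=\sigma+2\pi(s-s_0)e,\qquad A'(s)=2\pi\int_Z\frac{\omega_s^{2k-1}}{(2k-1)!}.
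\end{equation}
The following identity is an instance of the Duistermaat--Heckman formula with a characteristic class inserted; compare \cite{JK}.

\begin{proposition}\label{prop:CW}
For $f\in C_c^\infty(s_0,\infty)$,
$$
\int_\M f(H)|\Rm|^2\dd V-\frac12\int_\M f''(H)|\nabla V|^2\dd V
=16\pi^3\int f(s)P(s)\,\dd s,
$$
where $P(s):=\int_Z\kappa\,\omega_s^{2k-3}/(2k-3)!$.
\end{proposition}

\begin{proof}
Use the Cartan differential $\dd-\varepsilon\iota_V$, and write $\omega^{[j]}=\omega^j/j!$. For an equivariant form $\gamma=\gamma_4+\varepsilon\gamma_2+\varepsilon^2\gamma_0$ on $\{H>s_0\}$, put
$$
I(\gamma)=\int\Bigl(f(H)\gamma_4\,\omega^{[2k-2]}-f'(H)\gamma_2\,\omega^{[2k-1]}+f''(H)\gamma_0\,\omega^{[2k]}\Bigr).
$$
Let $\beta$ be an invariant odd form and $u$ a compactly supported function. Stokes' theorem and $\dd H=-\iota_V\omega$ give
$$
\int u(H)\,\dd\beta\wedge\omega^{[j]}=-\int u'(H)\,\iota_V\beta\wedge\omega^{[j+1]}.
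$$
Hence $I$ vanishes on equivariantly exact forms.

Take $\gamma=\tr(R+\varepsilon\mathfrak m)^2/16\pi^2$, where $\mathfrak m=\pm\nabla V$ is the moment of the Levi-Civita connection. This form represents the equivariant class $-\ch_2(T\M)$. Its term $\gamma_2$ is a linear combination of the $R_{ab}$, so $\gamma_2\,\omega^{[2k-1]}=0$. Also $\gamma_0=-|\nabla V|^2/16\pi^2$. By \eqref{eq:c2}, the left side of the proposition is $8\pi^2I(\gamma)$.

The circle acts locally freely on $\{H>s_0\}$. There $\gamma$ is equivariantly cohomologous to the pullback of a representative of $\kappa$. For that representative, integration over the circle orbits gives $I=2\pi\int fP\,\dd s$.
\end{proof}

\subsection{The generic singular spectral curve}

\begin{lemma}\label{lem:node}
The discriminant is an irreducible hypersurface. For generic $b\in\Delta$, the curve $\Sigma_b$ is irreducible and its only singularity is one node.
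\end{lemma}

\begin{proof}
If $r=2$, then $g\geq3$ and $\Delta$ is the cone over the dual variety of the bicanonical curve. A generic point of it is a quadratic differential with one double zero and otherwise simple zeros.

Suppose $r\geq3$, and let $\lambda$ be the tautological section on the total space of $K_X$. The sections $\lambda^r$ and $a_j\lambda^{r-j}$, with $a_j\in H^0(K_X^j)$ and $j\geq2$, embed this surface in $\PP^k$. Indeed, $K_X^r$ is very ample and $K_X^{r-1}$ has no base points. Spectral curves are the hyperplane sections in an affine chart of the dual space. Thus $\Delta$ is the image of a nonempty open subset of the conormal variety, which is irreducible of dimension $k-1$. The map has a nonempty finite fiber over the reduced curve $\lambda^r=q$ when $q\neq0$ has a multiple zero. Hence $\Delta$ is an irreducible hypersurface. When the dual variety is a hypersurface, in characteristic zero, a generic tangent hyperplane cuts out exactly one singular point, an ordinary double point \cite{Katz}.

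Finally, two spectral curves of ranks $r_1,r_2$ have intersection number $r_1r_2(2g-2)\geq2$. A spectral curve with a single node is therefore irreducible.
\end{proof}

Let $\phi:\C^2\to\B$ be a generic polynomial map whose $H^0(K_X^j)$ component is homogeneous of degree $j$. Evaluation at a nonzero point is a submersion from the space of such maps to $\B$. By Sard's theorem and a dimension count, the restriction of $\phi$ to $\C^2\setminus0$ has the following properties:
\begin{itemize}
\item it avoids $0$ and is transverse to $h$;
\item it meets $\Delta$ transversally, and only at smooth points that are generic in the sense of Lemma~\ref{lem:node}.
\end{itemize}
It induces $\bar\phi:\PP^1\to\PP$, and $\bar\phi^*e$ has degree one.

\begin{lemma}\label{lem:degree}
Exactly $D$ points of $\PP^1$ map to $\Delta$. Equivalently, the reduced equation of $\Delta$ has weighted degree $D$.
\end{lemma}

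\begin{proof}
The spectral curves over $\PP^1$ form a surface $S$ in the total space of $K_X\boxtimes\mathcal O(1)$ over $X\times\PP^1$. It is smooth by Bertini's theorem and has degree $r$ over $X\times\PP^1$. Put $x=c_1(K_X)$ and $y=c_1(\mathcal O(1))$. Then
$$
c(TS)=(1-x)(1+2y)\frac{1+x+y}{1+r(x+y)},\qquad c_2(TS)=(2r^2-3r-1)\,xy .
$$
Thus $S$ has Euler characteristic $r(2r^2-3r-1)(2g-2)$. A smooth fiber has Euler characteristic $-r^2(2g-2)$, and a nodal fiber has one more. The number of nodal fibers is therefore
$$
r(2r^2-3r-1)(2g-2)+2r^2(2g-2)=D .\qedhere
$$
\end{proof}

\subsection{Prym volumes}

\begin{lemma}\label{lem:prym}
Suppose that $\Sigma_b$ is integral, with normalization $\pi:C\to X$. Let $N$ be the variety of line bundles $L$ on $C$ with $\det\pi_*L\simeq\Lambda$, mapped to $h^{-1}(b)$ by direct image. If $n=\dim N$, then
$$
\int_N\frac{\omega^n}{n!}=r^g(4\pi^2)^n .
$$
\end{lemma}

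\begin{proof}
The variety $N$ is a translate of the kernel of the norm map. Let $\vartheta$ be the theta class of $\Jac(C)$. A normalized Poincar\'e bundle on $C\times N$ has first Chern class $d\,[\mathrm{pt}]+\gamma$, where $\gamma\in H^1(C)\otimes H^1(N)$ and $\gamma^2=-2[\mathrm{pt}]\vartheta$. Let $\mathbb E$ be its direct image on $X\times N$. The determinant is fixed, so Grothendieck--Riemann--Roch gives
$$
c_1(\mathbb E)=(\deg\Lambda)[\mathrm{pt}],\qquad \ch_2(\mathbb E)=-[\mathrm{pt}]\vartheta .
$$
Hence $c_2(\End\mathbb E)=2r[\mathrm{pt}]\vartheta$. By \eqref{eq:class}, the class $[\omega]$ restricts to $4\pi^2\vartheta$.

Let $m$ be the order of the kernel of $\pi^*:\Jac(X)\to\Jac(C)$. By duality, $N$ has $m$ components. The pullback of $\vartheta$ to $\Jac(X)$ is $r$ times the principal polarization, so $\pi^*\Jac(X)$ has degree $r^g/m$. Complementary subvarieties of a principally polarized abelian variety have equal degrees \cite[Section 12.1]{BL}. Each component of $N$ therefore has degree $r^g/m$.
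\end{proof}

For smooth $\Sigma_b$, the variety $N$ is the whole fiber \cite{BNR}. Expanding \eqref{eq:DH} and using $e^k=0$, we find that $A$ is a polynomial of degree $k$ for $s\geq s_0$, with
\begin{equation}\label{eq:volume}
A(s)=\frac{r^g(4\pi^2)^k}{\Pi\,k!}(2\pi s)^k+O(s^{k-1}).
\end{equation}
For $r=2$ this is the sublevel formula of \cite[Theorem 1.5]{Cao}, obtained there by the same reduction.

\subsection{The intersection number}

\begin{proposition}\label{prop:P}
The polynomial $P$ satisfies
$$
P(s)=\frac{D\,r^g(4\pi^2)^{k-1}}{\Pi}\,\frac{(2\pi s)^{k-2}}{(k-2)!}+O(s^{k-3}).
$$
\end{proposition}

\begin{proof}
On a smooth fiber, $T\M$ is an extension of trivial bundles. Hence $\int_Z\kappa\,e^{k-1}\sigma^{k-2}=0$. Together with \eqref{eq:DH} and $e^k=0$, this gives
$$
P(s)=\frac{(2\pi s)^{k-2}}{(k-2)!}\int_Z\kappa\,e^{k-2}\frac{\sigma^{k-1}}{(k-1)!}+O(s^{k-3}).
$$
The class $\bar h_*(\kappa\,\sigma^{k-1}/(k-1)!)\in H^2(\PP)$ equals $\mu e$ for some number $\mu$, and the integral above is $\mu/\Pi$.

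To compute $\mu$, form
$$
W:=\bigl((\C^2\setminus0)\times_{\B}\M\bigr)/\C^*\xrightarrow{\ f\ }\PP^1 .
$$
By transversality, $W$ is a compact complex manifold of dimension $k+1$, and
$$
\mu=\int_W\kappa\,\frac{\sigma^{k-1}}{(k-1)!}.
$$
In $K$-theory, $\mathcal T$ and $TW$ differ by a class pulled back from $\PP^1$. Such classes have $\ch_2=0$, so $\kappa=-\ch_2(TW)$ on $W$.

We next describe the $D$ singular fibers. Each consists of the rank-one torsion-free sheaves on an irreducible one-nodal curve whose direct image has determinant $\Lambda$ \cite{BNR}. The compactified Jacobian of such a curve is smooth at line bundles. Along the direct images of line bundles on the normalization, it is locally the product of a node and a smooth space \cite{OS}. The determinant map is \'etale locally a product, because of the action of $\Jac(X)$. Thus the singular locus of our fiber is the variety $N$ of Lemma~\ref{lem:prym}, with $n=k-1$. Near $N$ there are coordinates on $W$ in which $f=uv$.

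Let $\mathcal N\subset W$ be the union of these $D$ loci. The image of $\dd f$ is the ideal of $\mathcal N$ tensored with $f^*T\PP^1$. Its kernel is locally free of rank $k$; near $\mathcal N$ it is generated by $u\partial_u-v\partial_v$ and the remaining coordinate fields.

The Hamiltonian vector fields of the components of $h$ define a map $f^*\mathcal V\to\ker\dd f$, where $\mathcal V$ is a bundle of rank $k$ on $\PP^1$. This map is an isomorphism outside $\mathcal N$. Since $\mathcal N$ has codimension two, it is an isomorphism everywhere. We obtain an exact sequence
$$
0\to f^*\mathcal V\to TW\to f^*T\PP^1\to f^*T\PP^1|_{\mathcal N}\to0 .
$$
Therefore $\kappa=[\mathcal N]$ on $W$. Lemma~\ref{lem:prym} now gives $\mu=D\,r^g(4\pi^2)^{k-1}$.
\end{proof}

\section{Curvature on geodesic balls}

\subsection{The derivative of the Killing field}

\begin{lemma}\label{lem:killing}
As $s\to\infty$,
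$$
\int_{\{|H-s|\leq\sqrt s\}}|\nabla V|^2\dd V=O(s^{k-1/2}).
$$
\end{lemma}

\begin{proof}
Put $w=2H-|V|^2$, which is nonnegative by \eqref{eq:lip}. The coarea formula, the divergence theorem and \eqref{eq:hom} give
$$
\frac{\dd}{\dd s}\int_{\{H\leq s\}}|V|^2\dd V=\int_{\{H=s\}}|\nabla H|=2kA(s).
$$
Since $A$ is eventually a polynomial of degree $k$, the leading terms cancel in
\begin{equation}\label{eq:w}
\frac{\dd}{\dd s}\int_{\{H\leq s\}}w\,\dd V=2sA'(s)-2kA(s)=O(s^{k-1}).
\end{equation}

For a Killing field on a Ricci-flat manifold, $\Box|V|^2=2|\nabla V|^2$. Hence $|\nabla V|^2=2k-\frac12\Box w$. Choose a cutoff $0\leq\eta\leq1$ that equals one on $[s-\sqrt s,s+\sqrt s]$, is supported in the doubled interval, and satisfies $|\eta'|\leq C/\sqrt s$ and $|\eta''|\leq C/s$. Then
$$
\Box(\eta(H))=\eta''(H)|V|^2+2k\eta'(H)
$$
is bounded independently of $s$. Integration by parts gives
$$
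\int\eta(H)|\nabla V|^2\dd V\leq C\int_{\{|H-s|\leq2\sqrt s\}}(1+w)\,\dd V .
$$
By \eqref{eq:volume} and \eqref{eq:w}, the right side is $O(s^{k-1/2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth}}

Apply Proposition~\ref{prop:CW} to two cutoffs $f_-$ and $f_+$. Both rise from $0$ to $1$ in a fixed way inside $(s_0,s_0+1)$. The first returns to $0$ on $[s-\sqrt s,s]$, and the second on $[s,s+\sqrt s]$. On these intervals we may take $|f_\pm''|\leq C/s$.

By Lemma~\ref{lem:killing}, the terms containing $f_\pm''$ are $O(s^{k-3/2})$. The integrals of $f_\pm(H)|\Rm|^2$ bracket $\mathcal E(s)$ up to a bounded error, and $P(s)=O(s^{k-2})$. Therefore
$$
\mathcal E(s)=16\pi^3\int_{s_0}^sP(u)\,\dd u+O(s^{k-3/2}).
$$
Proposition~\ref{prop:P} turns this into \eqref{eq:sublevel}.

Corollary~\ref{cor:dist} provides a constant $C$ such that, for large $R$,
$$
\{H\leq\tfrac12(R-C)^2\}\subset B(p,R)\subset\{H\leq\tfrac12(R+C)^2\}.
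$$
This proves \eqref{eq:ball}. The same inclusions and \eqref{eq:volume} give
$$
\Vol B(p,R)=\frac{r^g(4\pi^3)^k}{\Pi\,k!}R^{2k}+O(R^{2k-1}),
$$
and division proves \eqref{eq:mean}. \qed

\section{The curvature current}

\subsection{Quaternionic positivity}

We recall the calculus of \cite{Ver,AV}. Call a coframe at a point \emph{adapted} if
$$
g_{L^2}=\sum_j\bigl(|\dd z_j|^2+|\dd w_j|^2\bigr),\qquad \Omega=\sum_j\dd z_j\wedge\dd w_j .
$$
A $(2,0)$-form is \emph{real} if it equals $\sum a_j\dd z_j\wedge\dd w_j$ in some adapted coframe, with real $a_j$. It is \emph{nonnegative} if all $a_j\geq0$. Nonnegative forms make up a convex cone, and a product of $k$ of them is a nonnegative multiple of $\Omega^k$.

The operator $\partial_J=\pm J^{-1}\bar\partial J$ is a differential on forms of type $(*,0)$ and anticommutes with $\partial$. We fix its sign by
$$
\partial_Ju=\sum_j\bigl(u_{\bar z_j}\dd w_j-u_{\bar w_j}\dd z_j\bigr).
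$$
A real $\partial$-closed form is $\partial_J$-closed. The form $\partial\partial_Ju$ depends only on the average of the Hessian of $u$ under $1,I,J,K$. By \eqref{eq:hess}, this average is the same for $H$ as for $\frac12|w|^2$ in flat space. Hence
\begin{equation}\label{eq:potential}
\Omega=2\,\partial\partial_JH .
\end{equation}

For a compactly supported $(2k,0)$-form $\eta$, put $\langle\eta\rangle=\int(\eta/\Omega^k)\,\dd V$. This is a constant multiple of $\int\eta\wedge\overline\Omega{}^k$. It vanishes on $\partial$-exact and $\partial_J$-exact forms with compactly supported primitives. Consequently,
\begin{equation}\label{eq:parts}
\langle a\,\partial\partial_Jb\wedge S\rangle=\langle b\,\partial\partial_Ja\wedge S\rangle
\end{equation}
whenever $a$ has compact support and $S$ is closed for both operators.

The next form is, up to conjugation and a constant, the Rozansky--Witten form of the theta graph \cite{RW,HS}.

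\begin{lemma}
There is a nonnegative $(2,0)$-form $\Theta$ on $\M$ with
$$
\partial\Theta=\partial_J\Theta=0,\qquad \Theta\wedge\Omega^{k-1}=|\Rm|^2\,\Omega^k .
$$
\end{lemma}

\begin{proof}
Every $\alpha\in\mathfrak{sp}(k)$ lies in a Cartan subalgebra. In a suitable adapted coframe it therefore has the form
$$
\alpha=\frac{\ii}{2}\sum_ja_j\bigl(\dd z_j\wedge\dd\bar z_j-\dd w_j\wedge\dd\bar w_j\bigr).
$$
Put $\Theta_\alpha=2k\sum_ja_j^2\,\dd z_j\wedge\dd w_j$. In the product $\alpha^2\wedge\overline\Omega{}^{k-1}$, the terms with two different indices vanish. Direct calculation gives
$$
-4k^2\,\alpha^2\wedge\overline\Omega{}^{k-1}=\Theta_\alpha\wedge\overline\Omega{}^k,
\qquad
\Theta_\alpha\wedge\Omega^{k-1}=|\alpha|^2\Omega^k .
$$
Set $\Theta=\sum_{a<b}\Theta_{R_{ab}}$. By \eqref{eq:c2},
$$
\Theta\wedge\overline\Omega{}^k=32\pi^2k^2\,c_2\wedge\overline\Omega{}^{k-1}.
$$
Thus $\Theta$ is smooth and independent of the frame. The right side is closed and $\overline\Omega{}^k$ is closed and nowhere zero, so $\partial\Theta=0$. Reality gives $\partial_J\Theta=0$.
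\end{proof}

\subsection{A closed positive current on the base}

\begin{definition}
Let $b_i$ be linear coordinates on $\B$. For fixed $t$, define an algebra homomorphism $\psi\mapsto\psi^\sharp$ from forms on $\B$ to $(*,0)$-forms on $\M$ by
$$
u\mapsto u\circ h_t,\qquad
\dd b_i\mapsto\partial(b_i\circ h_t),\qquad
\dd\bar b_i\mapsto-\ii\,\partial_J(\bar b_i\circ h_t).
$$
For a test form $\psi$ of type $(k-1,k-1)$, set $T_t(\psi):=\langle\Theta\wedge\psi^\sharp\rangle$.
\end{definition}

Since $h_t$ is holomorphic, $(\partial\psi)^\sharp=\partial\psi^\sharp$ and $(\bar\partial\psi)^\sharp=-\ii\,\partial_J\psi^\sharp$. In particular,
$$
(\ii\partial\bar\partial u)^\sharp=\partial\partial_J(u\circ h_t).
$$
For a $(1,0)$-form $\zeta$, the form $(\ii\zeta\wedge\bar\zeta)^\sharp$ is nonnegative. Indeed, if $h_t^*\zeta=c\,\dd z_1$ in an adapted coframe, it equals $|c|^2\dd z_1\wedge\dd w_1$. It follows that $T_t$ is a closed positive $(1,1)$-current.

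\begin{lemma}\label{lem:limits}
The currents $T_t$, $t\geq1$, have locally bounded mass. Every weak limit as $t\to\infty$ is $c[\Delta]$ for some $c\geq0$.
\end{lemma}

\begin{proof}
A nonnegative form is bounded by a constant times its trace, so $|\Theta|\leq C|\Rm|^2$. For $\psi$ supported in a compact set $K$, the gradient estimate of Corollary~\ref{cor:dist} gives
$$
|T_t(\psi)|\leq C_K\|\psi\|_\infty\,\mu_t(K).
$$
By Lemma~\ref{lem:schur} and \eqref{eq:sublevel}, the numbers $\mu_t(K)$ are bounded.

If $K\cap\Delta=\varnothing$, Proposition~\ref{prop:regular} and \eqref{eq:hom} give
$$
\mu_t(K)\leq Ct^{2-2k}\,t^{-4}\,t^{2k}\longrightarrow0 .
$$
Every limit is thus a closed positive $(1,1)$-current supported on the irreducible hypersurface $\Delta$. The support theorem \cite[Chapter III, Section 2]{Dem} says that it is a multiple of $[\Delta]$.
\end{proof}

\begin{lemma}\label{lem:compare}
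If $T_t\to T$ along a sequence $t\to\infty$, then $\mu_t\to2^{k-1}\,T\wedge\omega_{\B}^{k-1}$ along the same sequence.
\end{lemma}

\begin{proof}
Fix a ball $U\subset\B$ and $0<\epsilon\leq1$. By convolution, choose a smooth plurisubharmonic function $Q_\epsilon$ with $|Q_\epsilon-Q|\leq\epsilon$ on $U$. Put
$$
u=H/t^2,\qquad v=Q_\epsilon\circ h_t .
$$
The forms $\partial\partial_Ju=\Omega/2t^2$ and $\partial\partial_Jv$ are nonnegative. By Lemma~\ref{lem:schur}, $|u-v|\leq\epsilon+C_0t^{-2}$ on $h_t^{-1}(U)$.

For $\chi\in C_c^\infty(U)$ and $0\leq j\leq k-1$, define
$$
m_j(\chi)=\bigl\langle(\chi\circ h_t)\,\Theta\wedge(\partial\partial_Ju)^{k-1-j}\wedge(\partial\partial_Jv)^j\bigr\rangle .
$$
The two extreme cases are
$$
m_0(\chi)=2^{1-k}\mu_t(\chi),\qquad
m_{k-1}(\chi)=T_t\bigl(\chi\,(\ii\partial\bar\partial Q_\epsilon)^{k-1}\bigr).
$$

Corollary~\ref{cor:dist} gives $\pm\partial\partial_J(\chi\circ h_t)\leq C_\chi\,\partial\partial_Ju$, with $C_\chi$ independent of $t$ and $\epsilon$. Take a nonnegative $\chi'\in C_c^\infty(U)$ equal to one on the support of $\chi$. Formula \eqref{eq:parts}, with $a=\chi\circ h_t$ and $b=u-v$, yields
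$$
|m_j(\chi)-m_{j+1}(\chi)|\leq C_\chi(\epsilon+C_0t^{-2})\,m_j(\chi').
$$
The quantity $m_0$ is bounded for each test function. By induction on $j$, so is each $m_j$, uniformly in $t$ and $\epsilon$. Summing over $j$ gives
$$
\bigl|2^{1-k}\mu_t(\chi)-T_t\bigl(\chi\,(\ii\partial\bar\partial Q_\epsilon)^{k-1}\bigr)\bigr|\leq C_\chi'(\epsilon+t^{-2}).
$$
First let $t\to\infty$ along the sequence, and then let $\epsilon\to0$. The Bedford--Taylor product is continuous under locally uniform convergence of potentials \cite[Chapter III, Section 3]{Dem}, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:identity}}

We first show that
\begin{equation}\label{eq:lelong}
\int_{\{Q<s\}}[\Delta]\wedge\omega_{\B}^{k-1}=\frac D\Pi(2\pi s)^{k-1}.
\end{equation}
Choose homogeneous coordinates $b_i$ of weights $d_i$, and pull back by the map $b_i=z_i^{d_i}$, which has degree $\Pi$. By Lemma~\ref{lem:degree}, $[\Delta]$ becomes the divisor of a homogeneous polynomial of degree $D$. The function $Q$ becomes homogeneous of degree two and comparable to $|z|^2$.

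The pulled-back integral, divided by $(2\pi s)^{k-1}$, is independent of $s$ by homogeneity. It equals the generalized Lelong number of this divisor for the weight $\frac12\log Q$. Demailly's comparison theorem identifies it with the ordinary Lelong number $D$ \cite[Chapter III, Sections 5 and 7]{Dem}. This proves \eqref{eq:lelong}.

By Lemmas~\ref{lem:limits} and~\ref{lem:compare}, every sequence $t\to\infty$ has a subsequence along which
$$
\mu_t\longrightarrow c'\,[\Delta]\wedge\omega_{\B}^{k-1}
$$
for some $c'\geq0$. Equation \eqref{eq:lelong} shows that the limit gives no mass to $\{Q=1\}$. Lemma~\ref{lem:schur} and \eqref{eq:sublevel} give $\mu_t\{Q<1\}\to2^{k-1}C_{\Rm}$. Hence
$$
c'\,\frac D\Pi(2\pi)^{k-1}=2^{k-1}C_{\Rm},
\qquad\text{so}\qquad
c'=\frac{8\pi^2r^g(4\pi^2)^{k-1}}{(k-1)!}.
$$
This value does not depend on the subsequence, and the theorem follows. \qed

\begin{corollary}
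For every $p\in\M$,
$$
R\sup_{B(p,2R)\setminus B(p,R)}|\Rm|\longrightarrow\infty\qquad(R\to\infty).
$$
\end{corollary}

\begin{proof}
Suppose the expression stays bounded along a sequence $R\to\infty$, and put $U=\{1<Q<3/2\}$. For large $R$, the set $h_R^{-1}(U)$ lies in the annulus. By \eqref{eq:hom}, we then have $\mu_R\leq C\,h_*\dd V$ on $U$. The same inequality holds for $\mu_\infty$. But $h_*\dd V$ gives no mass to $\Delta$, whereas $\mu_\infty(U\cap\Delta)>0$ by \eqref{eq:lelong}.
\end{proof}

\section{Comparison with equivariant localization}

We end with a consistency check on the constant in rank two. It is a leading-order calculation and is not used in any proof. By \eqref{eq:sublevel} and \eqref{eq:volume}, the mean of $|\Rm|^2$ for the weight $e^{-\varepsilon H}$ is asymptotic to
$$
\frac{D\varepsilon}{\pi}=\frac{20(g-1)\varepsilon}{\pi}\qquad(\varepsilon\downarrow0).
$$

Write $c_2(\End\mathbb E)=2\alpha\otimes[\mathrm{pt}]-\beta\otimes1+\cdots$, and let $\nu=\varepsilon/2\pi$ be the equivariant parameter. Grothendieck--Riemann--Roch for the deformation complex gives
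$$
-\ch_2(T\M)=2\nu\alpha-(2g-2)\beta+O(\nu^2).
$$
In the residue formula of \cite{CHS}, the integral of $\exp(a\alpha)$ has leading term proportional to $a^k\nu^{-k}$. This term comes from two poles at which $\beta$ takes the value $-2\nu/a+O(\nu^2)$, and our normalization is $a=2\pi^2$; see \cite[Proposition 5.4]{Cao}. To leading order, inserting $\alpha$ therefore multiplies the integral by $k/a$, and inserting $\beta$ multiplies it by $-2\nu/a$. The weighted mean of $-8\pi^2\ch_2(T\M)$ is then
$$
8\pi^2\bigl(2k+4(g-1)\bigr)\frac\nu a=\frac{20(g-1)\varepsilon}{\pi},
$$
in agreement with the count of nodal fibers.

\end{document}
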